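# A Constant-Factor Truthful Mechanism for One-Sided Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** We assign $n$ items to $n$ agents by lottery, without money, and every agent must receive an item. Abebe, Cole, Gkatzelis and Hartline gave a truthful mechanism that guarantees each agent a $2^{-O(\sqrt{\log n})}$ fraction of her utility in the Nash bargaining solution. We show that a constant fraction is achievable. Our mechanism has approximation ratio at most $100$ for every $n$, and at most $4e+O(n^{-1/2})$. It is anonymous and can be sampled exactly in expected polynomial time. We also prove that every truthful mechanism has ratio at least $e-o(1)$.

## 1. Introduction

In the one-sided matching problem of Hylland and Zeckhauser [HZ79], there are $n\ge2$ agents and $n$ items. Agent $i$ has a private value vector $v_i\in\mathbb R^n_{\ge0}$. A mechanism maps the reports to a doubly stochastic matrix $M$, which is implemented as a lottery over perfect matchings. Agent $i$ has utility $v_i\cdot M_i$, where $M_i$ is row $i$. The mechanism is *truthful* if reporting $v_i$ maximizes this utility, whatever the others report.

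For $n\ge3$, no mechanism is truthful, symmetric and Pareto efficient [Zho90]. Abebe, Cole, Gkatzelis and Hartline [ACGH20] therefore proposed to approximate the Nash bargaining solution whose disagreement point is a uniformly random matching. Let $u_i^*$ be agent $i$'s utility in that solution. A mechanism has *ratio* $\beta$ if
$$v_i\cdot M_i\ \ge\ u_i^*/\beta\qquad\text{for every profile and every agent } i .$$

### Previous results

- To our knowledge, the best previous ratio for a truthful mechanism is $O(2^{2\sqrt{\log n}})$ [ACGH20]. That mechanism samples half of the agents. The same paper shows that removing agents can reduce another agent's Nash utility by a factor $\Omega(2^{\sqrt{\log n}/2})$, so its analysis cannot give even a polylogarithmic ratio. It leaves open whether a constant ratio is possible.
- Every ordinal mechanism, including random serial dictatorship and probabilistic serial, has ratio at least $n-1$ [ACGH20].
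- If agents may be left unmatched, the partial allocation mechanism of Cole, Gkatzelis and Goel [CGG13] is truthful and gives each agent a $1/e$ fraction of her utility under maximum Nash welfare. Its truthfulness depends on discarding items.
- Probabilistic serial, which is not truthful, approximates Pareto efficiency and Nash welfare within $\Theta(\log n)$ [ILWM17, GTV25].

### New results

**Theorem 1.** There is a truthful, anonymous mechanism that always outputs a perfect matching and whose ratio $\beta_n$ satisfies
$$\beta_n\le100\quad\text{for all } n,\qquad\qquad \beta_n\le 4e+O(n^{-1/2}).$$
For rational reports, its lottery can be sampled exactly in expected polynomial time.

**Theorem 2.** Every truthful mechanism has ratio at least $e-o(1)$ as $n\to\infty$.

The optimal ratio is therefore $\Theta(1)$, and asymptotically it lies between $e$ and $4e$. Theorem 1 also shows that Zhou's impossibility costs only a constant factor.

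**Corollary 3.** Let $M$ be the output of our mechanism. No lottery gives every agent $i$ utility at least $\beta_n\,v_i\cdot M_i$, with strict inequality for some agent. Moreover, $M$ is a $4\beta_n$-approximation to the maximum Nash welfare $\max_Y\prod_i(v_i\cdot Y_i)^{1/n}$.

### The idea and its sources

Our mechanism resembles that of Huang and Kannan [HK12], and borrows its entropy term. They observed that the exponential mechanism maximizes a *free energy*, namely welfare plus entropy. They chose payments so that each agent's utility equals the increase in free energy caused by her presence. A single concave maximization then gives a mechanism that is both exactly truthful and insensitive to any one agent.

They use insensitivity to obtain privacy. We use it to obtain feasibility. We apply a VCG-style payment rule to the logarithms of the agents' gains, and collect a payment $P$ by scaling the agent's trade by $e^{-P}$, as in [CGG13]. The withheld probability must then go to somebody. We give it to one agent whose report is ignored, and we average over the choice of that agent. Excluding an agent in this way is a known method for balancing monetary budgets [GL79, Fal04].

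The main work is to prove that ignoring one random agent preserves, in expectation, a constant fraction of every agent's benchmark utility. We do not need differential privacy, and we work at low temperature. The insensitivity comes from concavity of the objective and from the prices supporting the bargaining solution. The entropy term makes the maximizer unique, which gives anonymity and exact sampling.

## 2. The benchmark

Let $\mathcal D$ be the set of doubly stochastic matrices, and let $w=(1/n,\dots,1/n)$. Agent $i$'s *disagreement utility* is $o_i=v_i\cdot w$. Her *gain* from a lottery $y$ is
$$g_i(y)=v_i\cdot y-o_i .$$
Call $i$ *active* if $v_i$ is not a constant vector. Inactive agents are indifferent among all outcomes.

Call a profile *degenerate* if all agents are active and have the same valuation up to positive affine transformations. As in [ACGH20], the benchmark is then the uniform matrix, so $u_i^*=o_i$. It is Pareto efficient because a positively weighted sum of the utilities is constant on $\mathcal D$.

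In every other profile, some matrix gives all active agents positive gain. To see this, let $c_i$ be the unit vector in the direction $v_i-o_i\mathbf 1$, with $c_i=0$ for inactive agents. The mean $\bar c$ of these vectors has norm less than $1$. For small $\varepsilon>0$, the rows $w+\varepsilon(c_i-\bar c)$ form a matrix in $\mathcal D$. The gain of an active agent $i$ is a positive multiple of $1-c_i\cdot\bar c>0$.

For such a profile, a *Nash bargaining solution* is a matrix $x\in\mathcal D$ maximizing $\sum_{i\text{ active}}\ln g_i(x_i)$. It is Pareto efficient. The utilities $u_i^*=v_i\cdot x_i$ are unique by strict concavity of the logarithm.

We write $a^+=\max(a,0)$ and $a^-=\max(-a,0)$.

## 3. The mechanism

Let $\tau=n^{-2}$, and let $H(X)=-\sum_{l,j}X_{lj}\ln X_{lj}$. On $\mathcal D$ we have $0\le\tau H\le(\ln n)/n$. For a set $S$ of agents and an agent $k$, define
$$W_S(X)=e^{\tau H(X)}\prod_{l\in S}g_l(X_l)^+,\qquad \mathcal D_k=\{X\in\mathcal D:X_k=w\},\qquad Z_k(S)=\max_{X\in\mathcal D_k}W_S(X).$$
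The function $\ln W_S$ is our free energy. It is strictly concave on the convex set where $W_S>0$.

All quantities in the following steps are computed from the reports.

**Step 1: one market for each ignored agent.** For each $k$, let $S_k$ be the set of active agents other than $k$.

If $Z_k(S_k)>0$, let $X^k$ be the unique maximizer of $W_{S_k}$ on $\mathcal D_k$, and set
$$f_i^k=\frac{W_{S_k\setminus\{i\}}(X^k)}{Z_k(S_k\setminus\{i\})}\in[0,1]\quad\text{for } i\in S_k,\qquad\qquad f_i^k=0\quad\text{for } i\notin S_k .$$
If $Z_k(S_k)=0$, let $X^k$ be the uniform matrix and set every $f_i^k=0$.

In the first case, $-\ln f_i^k$ is the free-energy payment of agent $i\in S_k$.

**Step 2: split each row.** For all $i$ and $k$, define a *kept* lottery and a *returned* lottery:
$$y_i^k=f_i^kX_i^k+(1-f_i^k)\,w,\qquad\qquad z_i^k=(1-f_i^k)X_i^k+f_i^k\,w .$$

**Step 3: output.** Agent $i$ receives what she keeps in all markets, together with everything returned in the market that ignores her:
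$$M_i=\frac1{2n}\sum_{k=1}^n y_i^k+\frac1{2n}\sum_{l=1}^n z_l^i .$$

**Lemma 4.** The matrix $M$ is doubly stochastic, and the mechanism is anonymous and truthful. Under truthful reporting, the numbers $U_i^k:=g_i(y_i^k)$ are nonnegative, and
$$v_i\cdot M_i\ \ge\ \frac12\Big(o_i+\frac1n\sum_kU_i^k\Big).\tag{1}$$
If $i\in S_k$ and $Z_k(S_k\setminus\{i\})>0$, then
$$U_i^k=\frac{Z_k(S_k)}{Z_k(S_k\setminus\{i\})}.\tag{2}$$

*Proof.* Each row $M_i$ is an average of $2n$ lotteries. Since $y_i^k+z_i^k=X_i^k+w$,
$$\sum_iM_i=\frac1{2n}\sum_k\sum_i(X_i^k+w)=\mathbf 1 .$$
So $M\in\mathcal D$. The construction involves no tie-breaking, so it commutes with relabeling the agents.

Fix an active agent $i$ and the reports of the others. Market $i$ does not use her report, so she cannot affect $y_i^i=w$ or any $z_l^i$.

Now let $k\ne i$, and let $R$ be the set of agents other than $i$ and $k$ whose reports are active. If $Z_k(R)=0$, then $f_i^k=0$ whatever she reports. Otherwise, consider her true gain $f_i^kg_i(X_i^k)$ from $y_i^k$. Under any report, it equals either $0$ or $W_R(X^k)\,g_i(X_i^k)/Z_k(R)$. It is therefore at most
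$$\frac{\max_{X\in\mathcal D_k}W_R(X)\,g_i(X_i)^+}{Z_k(R)} .$$
The truthful report attains this bound, including when the bound is zero. This proves truthfulness, nonnegativity and (2). Inactive agents are indifferent and have $U_i^k=0$.

Finally, (1) holds because $v_i\cdot z_l^i\ge0$. ∎

## 4. The approximation ratio

By (1), every agent gets at least $o_i/2$. This proves the bounds of Theorem 1 for inactive agents and for degenerate profiles. Since $u_i^*\le\sum_jv_{ij}=n\,o_i$, it also gives
$$\beta_n\le2n.\tag{3}$$

For the rest of this section, fix a non-degenerate profile and a Nash bargaining solution $x$.

### 4.1 Supporting prices

For active $l$, put $G_l=g_l(x_l)>0$ and $r_l(y)=g_l(y)/G_l$. For inactive $l$, put $r_l\equiv0$. Each $r_l$ is affine, and $r_l(w)=0$.

By first-order optimality, $x$ maximizes $\sum_lr_l(Y_l)$ over $Y\in\mathcal D$. Duality for this assignment problem gives $p,q\in\mathbb R^n$ such that
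$$r_l(y)\le p\cdot y+q_l\quad\text{for every lottery } y,\qquad\text{with equality at } y=x_l.\tag{4}$$
Shifting $p$ and $q$ in opposite directions, we may assume $p\cdot w=0$.

Put $\pi_k=p\cdot x_k$. Taking $y=w$ and $y=x_l$ in (4), and using $\sum_kx_k=nw$, we obtain
$$q_l\ge0,\qquad\sum_k\pi_k=0,\qquad\sum_lq_l\le n,\qquad\pi_k\le1.\tag{5}$$

Define
$$a_{lk}=r_l(x_k),\qquad\qquad\eta_k=\frac1n\sum_la_{lk}^- .$$
Thus $\eta_k$ measures how much the agents dislike the lottery of agent $k$. We have
$$a_{lk}\le\pi_k+q_l\le1+q_l,\qquad\sum_ka_{lk}=0,\qquad\frac1n\sum_k\eta_k\le2.\tag{6}$$
The first statement follows from (4) and (5). The second holds because $r_l(w)=0$. Together they give $\sum_ka_{lk}^-=\sum_ka_{lk}^+\le n(1+q_l)$, and summing over $l$ gives the third.

### 4.2 The effect of ignoring one agent

Fix an active agent $i$, and put $t=o_i/G_i$. Then
$$u_i^*=G_i(1+t),\qquad t\ge1/n,\qquad r_i(y)\ge-t\ \text{ for every lottery } y.\tag{7}$$

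In market $k$, agent $k$ holds $w$ instead of $x_k$, so other agents must absorb $x_k$. For $k\ne i$, call a nonempty set $A\subseteq[n]\setminus\{i,k\}$ of size $m$ *admissible for $k$* if $m+1\ge n/2$ and $a_{lk}>-m$ for all $l\in A$. Define its *cost* by
$$D(k,A)=1+\pi_k+\frac{\ln n}{n}+\frac{n-2}{m}-\sum_{l\in A}\ln\Big(1+\frac{a_{lk}}m\Big).\tag{8}$$

**Lemma 5.** Suppose $A$ is admissible for $k$. Let $\lambda\in(0,1)$ satisfy $b:=\lambda-(1+\lambda)t>0$. Then
$$U_i^k\ \ge\ G_i\,b\,e^{-\lambda(t+D(k,A))}.$$

*Proof.* Let $R=S_k\setminus\{i\}$ and $s=1/(m+1)$. We compare two points of $\mathcal D_k$.

*A point close to $x$.* Define $X_k=w$, and for $l\ne k$ define
$$X_l=\begin{cases}(1-s)x_l+s\,x_k,&l\in A,\\(1-s)x_l+s\,w,&l\notin A.\end{cases}$$
Since $sm=1-s$, the sum of all rows is
$$w+(1-s)(\mathbf 1-x_k)+(1-s)x_k+(sn-1)w=\mathbf 1 .$$
Hence $X\in\mathcal D_k$.

An active agent $l\in A$ has $r_l(X_l)=(1-s)(1+a_{lk}/m)>0$. Every other active agent $l\ne k$ has $r_l(X_l)=1-s$. Also $\ln(1-s)\ge-1/m$, $|R|\le n-2$, and $a_{lk}=0$ for inactive $l$. Therefore
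$$\sum_{l\in R}\ln r_l(X_l)\ \ge\ -\frac{n-2}m+\sum_{l\in A}\ln\Big(1+\frac{a_{lk}}m\Big).\tag{9}$$
In particular $Z_k(R)>0$. By (7), we also have $r_i(X_i)=1-s\ge1-2/n\ge1-2t$.

*The optimum without $i$.* Let $Y$ maximize $W_R$ on $\mathcal D_k$. By (4),
$$\sum_{l\ne k}\big(r_l(Y_l)-r_l(x_l)\big)\ \le\ p\cdot\sum_{l\ne k}(Y_l-x_l)=p\cdot(x_k-w)=\pi_k .$$
Inactive agents contribute zero to the left side, and agent $i$ contributes at least $-t-1$. Using $\ln r\le r-1$, we get
$$\sum_{l\in R}\ln r_l(Y_l)\le1+t+\pi_k.\tag{10}$$
Combining (9), (10) and $0\le\tau H\le(\ln n)/n$ gives
$$\ln W_R(Y)-\ln W_R(X)\le t+D(k,A).$$

*Interpolation.* Let $X'=\lambda X+(1-\lambda)Y\in\mathcal D_k$. By concavity of the free energy,
$$W_R(X')\ge Z_k(R)\,e^{-\lambda(t+D(k,A))}.$$
Moreover, $r_i(X_i')\ge\lambda(1-2t)-(1-\lambda)t=b$. Thus $Z_k(S_k)\ge G_i\,b\,W_R(X')$, and the lemma follows from (2). ∎

**Lemma 6.** Let $0<\lambda\le1/2$ and $0<\rho\le1/e$. Suppose there is a set $K\subseteq[n]\setminus\{i\}$, with an admissible set $A_k$ for each $k\in K$, such that
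$$\frac1n\sum_{k\in K}e^{-\lambda D(k,A_k)}\ge\rho .$$
Then $v_i\cdot M_i\ge\frac{\lambda\rho}2\,u_i^*$.

*Proof.* Let $b=\lambda-(1+\lambda)t$. If $b\le0$, then
$$\frac{o_i}{u_i^*}=\frac t{1+t}\ge\frac\lambda{1+2\lambda}\ge\lambda\rho,$$
and the bound $v_i\cdot M_i\ge o_i/2$ suffices.

Otherwise $0<b\le\lambda$, so $be^{-\lambda t}\ge b-\lambda^2t$. By (1) and Lemma 5,
$$\frac{2\,v_i\cdot M_i}{G_i}\ \ge\ t+\rho\,b\,e^{-\lambda t}\ \ge\ \lambda\rho(1+t)+t\big(1-\rho(1+\lambda)^2\big).$$
The last term is nonnegative because $\rho(1+\lambda)^2\le9/(4e)<1$. Now apply (7). ∎

It remains to choose the sets $A_k$.

### 4.3 Ratio 100 for every $n$

By (3), we may assume $n\ge51$. Let $K_0=\{k:\eta_k\le4\}$. By (6), $|K_0|\ge n/2$. The mean of $\eta_k$ over $K_0$ is at most $2$, since only the largest values were removed. Put $K=K_0\setminus\{i\}$.

For $k\in K$, let $A_k$ consist of the $m=\lceil(n-2)/2\rceil\ge25$ agents outside $\{i,k\}$ with the largest values $a_{lk}$.

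For each $l\in A_k$, at least $n-1-m\ge(n-1)/2$ agents $l'$ satisfy $a_{l'k}\le a_{lk}$. Hence
$$a_{lk}^-\le\frac{2n\eta_k}{n-1}\le8.16<\frac m3,$$
so $A_k$ is admissible.

The mean of $a_{lk}^-$ over $A_k$ is at most $n\eta_k/(n-2)$. Also $-\ln(1-y)\le\frac32y$ for $0\le y\le\frac13$. So (8) gives
$$D(k,A_k)\le1+1+0.1+2+\frac32\cdot\frac{n\eta_k}{n-2}\le4.1+1.6\,\eta_k .$$

Take $\lambda=1/8$. Apply Jensen's inequality to $e^{-(4.1+1.6\eta_k)/8}$ over $K_0$, and then remove the possible term $k=i$:
$$\frac1n\sum_{k\in K}e^{-D(k,A_k)/8}\ \ge\ \frac12e^{-7.3/8}-\frac1n\ >\ \frac16 .$$
Lemma 6 with $\rho=1/6$ gives ratio at most $96$.

### 4.4 Ratio $4e+O(n^{-1/2})$

Assume $n\ge100$. This time almost all agents share the absorption. Define
$$L=\{l\ne i:q_l\le\sqrt n\},\qquad\qquad\mu_k=\frac1{|L|}\sum_{l\in L}a_{lk}.$$
By (5), $|L|\ge n-1-\sqrt n$. By (5) and (6),
$$\sum_k\mu_k=0,\qquad\qquad-2\eta_k\le\mu_k\le\pi_k+2.\tag{11}$$

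Let $K=\{k\ne i:\eta_k\le\sqrt n/4\}$. By Markov's inequality, $K$ omits at most a $9/\sqrt n$ fraction of the agents. For $k\in K$, let
$$A_k=\{l\in L\setminus\{k\}:a_{lk}\ge-\sqrt n\},\qquad m=|A_k| .$$
We make three estimates.

*Size.* At most $\eta_k\sqrt n$ agents have $a_{lk}<-\sqrt n$. So $n-m\le(1.2+\eta_k)\sqrt n\le n/2$, and
$$\frac{n-2}m\le1+\frac{2.4+2\eta_k}{\sqrt n}.$$

*First moment.* Removing the smallest entries cannot decrease a mean. So the mean of $a_{lk}$ over $A_k$ is at least its mean over $L\setminus\{k\}$. The latter equals $\mu_k$ if $k\notin L$, and $\mu_k+(\mu_k-a_{kk})/(|L|-1)$ if $k\in L$. Since $a_{kk}\le1$ and $|L|-1\ge n/2$, (11) gives
$$\sum_{l\in A_k}\frac{a_{lk}}m\ \ge\ \mu_k-\frac{0.2+0.4\eta_k}{\sqrt n}.$$

*Second moment.* For $l\in A_k$, (6) gives $|a_{lk}|\le1.1\sqrt n\le m/2$. In particular, $A_k$ is admissible. By (5) and (6), $\sum_l|a_{lk}|\le n(2+\eta_k)$. Hence
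$$\sum_{l\in A_k}\Big(\frac{a_{lk}}m\Big)^2\le\frac{4.4\,(2+\eta_k)}{\sqrt n}.$$

Substitute these estimates into (8), using $\ln(1+y)\ge y-y^2$ for $|y|\le\frac12$ and $\ln n\le\sqrt n$. For $k\in K$ we obtain
$$D(k,A_k)\ \le\ E_k:=2+\pi_k-\mu_k+\frac{13+7\eta_k}{\sqrt n}.$$

The number $E_k$ is defined for every $k\in[n]$, and it is nonnegative by (11). By (5), (6) and (11), its mean over $[n]$ is at most $2+27/\sqrt n$. Jensen's inequality gives
$$\frac1n\sum_{k\in K}e^{-D(k,A_k)/2}\ \ge\ \frac1n\sum_{k=1}^ne^{-E_k/2}-\frac9{\sqrt n}\ \ge\ \frac1e-\frac{14}{\sqrt n}.$$
For large $n$, apply Lemma 6 with $\lambda=1/2$ and $\rho=1/e-14/\sqrt n$. The ratio is at most $4/\rho=4e+O(n^{-1/2})$.

## 5. Exact sampling

Rounding the entries of $M$ could destroy exact truthfulness. We instead refine the precision on demand, an idea also used in [DRY11]. Let $B$ be the bit length of the input. The mechanism is invariant under rescaling a report, so assume that all values lie in $[0,1]$.

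**Approximating $M$.** The mechanism uses $O(n^2)$ programs $Z_k(S)$. For empty $S$, the maximizer is the uniform matrix. For nonempty $S$, linear programming computes
$$\gamma=\max_{X\in\mathcal D_k}\ \min_{l\in S}g_l(X_l)$$
exactly. We have $Z_k(S)>0$ if and only if $\gamma>0$, and in that case $\gamma\ge2^{-\mathrm{poly}(B)}$.

Suppose $\gamma>0$. All gains are at most $1$, and $1\le e^{\tau H}\le2$. So the maximizer lies in the rational polytope
$$\{X\in\mathcal D_k:\ g_l(X_l)\ge\gamma^n/2\ \text{ for all } l\in S\}.$$
The ellipsoid method [GLS88] maximizes $\ln W_S$ over this polytope to additive error $\varepsilon$ in time $\mathrm{poly}(B,\log(1/\varepsilon))$. The entropy term makes $\ln W_S$ strongly concave with parameter $\tau$. The point found is therefore within Euclidean distance $\sqrt{2\varepsilon/\tau}$ of the maximizer.

All denominators in Step 1 are at least $2^{-\mathrm{poly}(B)}$. Hence $M$ can be computed to entrywise error $2^{-d}$ in time $\mathrm{poly}(B,d)$.

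**Sampling.** Put $R_0=M$. Given $R_{d-1}\in\mathcal D$, compute a matrix $\tilde R$ whose entries are rationals of $O(\log n)$ bits and which satisfies
$$0\le\tilde R\le R_{d-1},\qquad\qquad\sum_{l,j}(R_{d-1}-\tilde R)_{lj}\le\tfrac12 .$$

Some $Q_d\in\mathcal D$ satisfies $Q_d\le2\tilde R$. To see this, write $R_{d-1}$ as a convex combination of permutation matrices. For each entry in turn, reduce the weights of the permutations using that entry, just enough that their total is at most the corresponding entry of $\tilde R$. At most half of the total weight is removed, so renormalizing gives the required matrix.

Find such a $Q_d$ by linear programming, and put $R_d=2R_{d-1}-Q_d\in\mathcal D$. Then
$$R_d=2^d\Big(M-\sum_{c\le d}2^{-c}Q_c\Big).$$
So $Q_d$ is computable in time $\mathrm{poly}(B,d)$, and $M=\sum_{d\ge1}2^{-d}Q_d$.

Draw $d$ with probability $2^{-d}$, and sample a matching from a Birkhoff decomposition of $Q_d$. The marginals are exactly $M$, and the expected running time is polynomial. This completes the proof of Theorem 1. ∎

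## 6. Proof of Corollary 3

A lottery violating the first claim would Pareto dominate the benchmark, which is impossible.

For the second claim, it suffices to show that $\prod_lv_l\cdot Y_l\le4^n\prod_lu_l^*$ for every $Y\in\mathcal D$.

In a degenerate profile, let $v$ be the common valuation, shifted to have minimum zero. Then $v_l\cdot Y_l/u_l^*\le1+v\cdot Y_l/(v\cdot w)$. The right side has mean $2$ over $l$, so the AM–GM inequality applies.

Otherwise, use the prices of Section 4.1, and let $P=-\min_jp_j\ge0$. For active $l$, put $t_l=o_l/G_l$. Applying (4) to a cheapest item gives $P\le t_l+q_l$, so $1+P\le(1+t_l)(1+q_l)$. Also, (4) and $\pi_l\ge-P$ give $r_l(Y_l)\le1+p\cdot Y_l+P$. Since $p\cdot Y_l+P\ge0$,
$$v_l\cdot Y_l\ \le\ u_l^*\Big(1+\frac{p\cdot Y_l+P}{1+t_l}\Big)\ \le\ u_l^*\,(1+q_l)\Big(1+\frac{p\cdot Y_l+P}{1+P}\Big).$$
The final bound holds trivially for inactive agents. By (5) and $\sum_lp\cdot Y_l=0$, each of the last two factors has mean at most $2$ over $l$. Apply AM–GM to each factor. ∎

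## 7. Proof of Theorem 2

We build a chain of types, each tempted to imitate the next. We then average over independently drawn types, as is standard in the study of large markets [AB19].

**The instance.** Fix an integer $T\ge1$ and $\delta\in(0,1/4)$, and put $h=(1-2\delta)/T$. There are item classes $0,1,\dots,T$ and $*$, with masses
$$\theta_c=\delta^{c+1}\quad(0\le c\le T),\qquad\qquad\theta_*=1-\sum_{c=0}^T\theta_c .$$
Divide the $n$ items among the classes so that the vector $\sigma$ of class frequencies tends to $\theta$ as $n\to\infty$.

There is one agent type for each class. Type $c$ has value $1$ for items of class $c$. If $0\le c<T$, it also has value $1+h$ for items of class $c+1$. All other values are zero. Write $v_c$ for this valuation, viewed as a vector indexed by classes.

**Claim.** If the vector $\nu$ of type frequencies tends to $\theta$, then every agent's benchmark utility tends to $1$.

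*Proof.* By symmetry and concavity, the benchmark utilities are those of an optimal solution of
$$\max\ \sum_c\nu_c\ln(v_c\cdot\zeta_c-v_c\cdot\sigma)\qquad\text{subject to}\qquad\sum_c\nu_c\zeta_c=\sigma,\tag{12}$$
where each $\zeta_c$ is a lottery over classes.

First let $\nu=\sigma=\theta$. The *diagonal* solution gives every type its own class. Its gains are $G_c=1-v_c\cdot\theta\in(0,1]$, and $G_c\ge1-2\delta$ for $c\ne*$.

Set prices $p_c=c/T$ and $p_*=0$. For each type $c$, the expression $v_c(j)/G_c-p_j$ is maximized at $j=c$. Indeed, it is nonnegative at $j=c$, it is nonpositive at classes of value zero, and $h/G_c\le1/T$ for $c\ne*$.

Sum these inequalities with weights $\theta_c\zeta_c(j)$. The prices cancel, so every feasible $\zeta$ satisfies
$$\sum_c\theta_c\,\frac{v_c\cdot\zeta_c-v_c\cdot\theta}{G_c}\le1 .$$
Since $\ln r\le r-1$, with equality only at $r=1$, the diagonal solution is optimal. Moreover, every optimal solution gives all types utility $1$.

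Now let $(\nu,\sigma)\to(\theta,\theta)$. There are feasible solutions tending to the diagonal one: assign mass $\min(\nu_c,\sigma_c)$ of class $c$ to type $c$, and assign the rest arbitrarily. By upper semicontinuity of the objective, every limit point of optimal solutions of (12) is optimal for the limiting program. Compactness proves the claim. ∎

**The chain of incentives.** Consider a truthful mechanism with ratio $\beta$. Choose an agent uniformly at random, and draw the other agents' types independently from $\theta$. Let $\xi_c$ be her expected lottery over classes when she reports type $c$, and put $V_c=v_c\cdot\xi_c$. By the claim and the law of large numbers,
$$V_T\ge(1-o(1))/\beta .$$

Feasibility gives $\sum_c\theta_c\xi_c=\sigma$. So for large $n$ and $0\le c<T$,
$$\xi_c(c+1)\le\sigma_{c+1}/\theta_c\le2\delta .$$
It follows that $V_c\le\xi_c(c)+4\delta$ for $0\le c\le T$. In particular, $V_0\le1+4\delta$.

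Type $c$ does not benefit from reporting $c+1$. Hence, for $0\le c<T$,
$$V_c\ \ge\ (1+h)\,\xi_{c+1}(c+1)\ \ge\ (1+h)(V_{c+1}-4\delta).$$
Iterating gives
$$\frac{1-o(1)}\beta\ \le\ V_T\ \le\ \Big(1+\frac{1-2\delta}T\Big)^{-T}+4\delta(T+1).$$
Let $n\to\infty$, then $\delta\to0$, and then $T\to\infty$. The right side tends to $1/e$, which proves Theorem 2. ∎

## 8. Remaining questions

The exact asymptotic ratio, between $e$ and $4e$, remains open. We also do not know whether a truthful mechanism with constant ratio can be envy-free, or can guarantee every agent her full disagreement utility $o_i$. Our analysis guarantees $o_i/2$.

## References

- **[AB19]** E. Azevedo and E. Budish. Strategy-proofness in the large. *Review of Economic Studies*, 2019.
- **[ACGH20]** R. Abebe, R. Cole, V. Gkatzelis and J. Hartline. A truthful cardinal mechanism for one-sided matching. *SODA*, 2020. arXiv:1903.07797.
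- **[CGG13]** R. Cole, V. Gkatzelis and G. Goel. Mechanism design for fair division: allocating divisible items without payments. *EC*, 2013.
- **[DRY11]** S. Dughmi, T. Roughgarden and Q. Yan. From convex optimization to randomized mechanisms: toward optimal combinatorial auctions. *STOC*, 2011.
- **[Fal04]** B. Faltings. A budget-balanced, incentive-compatible scheme for social choice. *Agent-Mediated Electronic Commerce VI*, 2004.
- **[GL79]** J. Green and J.-J. Laffont. *Incentives in Public Decision-Making*. North-Holland, 1979.
- **[GLS88]** M. Grötschel, L. Lovász and A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
- **[GTV25]** J. Garg, Y. Tao and L. Végh. Tight efficiency bounds for the probabilistic serial and related mechanisms. arXiv:2507.03359.
- **[HK12]** Z. Huang and S. Kannan. The exponential mechanism for social welfare: private, truthful, and nearly optimal. *FOCS*, 2012.
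- **[HZ79]** A. Hylland and R. Zeckhauser. The efficient allocation of individuals to positions. *Journal of Political Economy*, 1979.
- **[ILWM17]** N. Immorlica, B. Lucier, G. Weyl and J. Mollner. Approximate efficiency in matching markets. *WINE*, 2017.
- **[Zho90]** L. Zhou. On a conjecture by Gale about one-sided matching problems. *Journal of Economic Theory*, 1990.
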